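\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{rem}[definition]{Remark}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{teo}[definition]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}

\title{\bf Determining the Lipschitz nice dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Lipschitz stable mappings are dense among the proper smooth mappings from an $n$-manifold to a $p$-manifold if and only if $(n,p)$ is in Mather's nice dimensions. This answers a question of Ruas and disproves a conjecture of Nguyen, Ruas and Trivedi. We then construct a proper mapping $\R^8\to\R^6$ which is Lipschitz stable but not $C^\infty$ stable.
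\end{abstract}

\section{Introduction}

Whether every smooth mapping can be approximated by stable ones is among the founding questions of Singularity Theory. Following the work of Whitney and Thom, Mather proved that $C^\infty$ stable mappings are dense among proper mappings exactly when the pair $(n,p)$ lies in an explicit range, the nice dimensions (\cite{M5}, \cite{M6}). For $C^1$ stability the range is the same (du Plessis and Wall, \cite{dPW}), while topologically stable mappings are always dense (\cite{GWPL}). Since smooth moduli cannot be avoided outside the nice dimensions, these have become the usual setting for classification. Examples are the description of corank one multigerms of codimension one by Cooper, Mond and Wik Atique (\cite{CMW}) and of codimension two by Oset Sinha, Ruas and Wik Atique (\cite{ORW}).

Much less is known about bi-Lipschitz equivalence, the natural candidate for enlarging this setting without giving up all metric information. It has moduli for functions (Henry and Parusi\'nski, \cite{HP}) and, as Fernandes has recently shown, for finite holomorphic germs from the plane to the plane (\cite{F}). Those examples do not tell us in which dimensions a generic mapping has moduli. In the other direction, bi-Lipschitz contact equivalence has no moduli (\cite{RV}), and Ruas and Trivedi proved that the unimodular strata in the boundary of the nice dimensions are bi-Lipschitz contact trivial (\cite{RT}).

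The pairs $(n,p)$ for which Lipschitz stable mappings are dense are called the \emph{Lipschitz nice dimensions}. In her survey \cite{R}, Ruas presents their determination as the main open question on density of stable mappings. Nguyen, Ruas and Trivedi conjectured that they contain the boundary of the nice dimensions (\cite[Conjecture 9.1]{R}).

Here we solve the problem for all $(n,p)$: the Lipschitz nice dimensions are exactly the nice dimensions (Theorem \ref{main}). In particular the conjecture fails at every pair in the boundary. One might then expect Lipschitz stability and $C^\infty$ stability to be the same property. They are not: we construct a proper mapping $\R^8\to\R^6$ which has the first and not the second (Theorem \ref{example}). To our knowledge no such mapping was known.

The difficulty is that a bi-Lipschitz equivalence need not have a derivative at the singular point. We find linear algebra in the nearby multigerms instead. A homogeneous quadratic map takes the same value at $x$ and $-x$, and so has a whole family of non-stable bigerms. The directions in which each bigerm persists form a linear subspace of the space of unfolding parameters, and we show that these subspaces force a Lipschitz equivalence to preserve the modulus. Contact equivalence does not see them, so there is no conflict with \cite{RT}. Several ingredients come from earlier work. Rescaling is used as in \cite{S}, \cite{NRT} and \cite{N}. Reading invariants from the images of the differential at nearby points is the idea behind the probes of \cite{dPW}. The ratio in Proposition \ref{pencil} is in the spirit of \cite{HP} and \cite{F}, and the passage from moduli to non-density goes back to Thom and Mather.

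In \S2 we set up the terminology. In \S3 we attach to a germ a family of quadratic maps and study its bigerms. In \S4 we obtain Lipschitz invariants for the strata which bound the nice dimensions, and in \S5 we deduce the density theorem. The example occupies \S6.

\section{Notation}

Let $N$ and $P$ be smooth second countable manifolds without boundary, of dimensions $n$ and $p$. The space $C^\infty_{pr}(N,P)$ of proper smooth mappings carries the Whitney topology and is assumed to be non-empty.

\begin{definition}
Two mappings, or two germs, $f$ and $g$ are Lipschitz equivalent if $\psi\circ f=g\circ\varphi$ for homeomorphisms $\varphi,\psi$ which are locally Lipschitz and have locally Lipschitz inverses. A mapping is Lipschitz stable if it is Lipschitz equivalent to all the mappings in some neighbourhood of it.
\end{definition}

The word stable on its own means $C^\infty$ stable. By \cite{M5} and \cite{M6}, stable mappings are dense in $C^\infty_{pr}(N,P)$ if and only if $n<\sigma(k)$, where $k=p-n$ and
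\[
\begin{array}{c|c|c|c|c|c}
 & k\le-3 & k=-2 & k=-1 & 0\le k\le3 & k\ge4\\ \hline
\sigma(k) & 7-k & 8 & 9 & 6k+9 & 6k+8
\end{array}
\]
These are the nice dimensions. Their boundary is given by $n=\sigma(k)$.

Put $E=\R^a$ and $T=\R^b$. A map from an open subset of $E\times\R^l$ to $T\times\R^l$ is \emph{prepared} if it has the form $F(x,u)=(f(x,u),u)$. It is \emph{full} at a point if the map $D_xf$, with values in $\Hom(E,T)$, is a submersion there. Let $J^r(a,b)$ be the space of polynomial maps $E\to T$ of degree at most $r$ without constant term. The \emph{reduced jet} $J_F(x,u)\in J^r(a,b)$ is the Taylor polynomial at $0$ of $v\mapsto f(x+v,u)-f(x,u)$.

A prepared germ at the origin is \emph{normalised} if $f(0,u)=0$ and $D_xf(0,0)=0$. A prepared germ whose reduced jet has no linear part can be normalised by translations and the target change $(y,u)\mapsto(y-f(0,u),u)$. This affects neither the reduced jet nor fullness.

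The letter $L$ denotes a common Lipschitz constant for the homeomorphisms under consideration and their inverses. We write $A\asymp B$ if each quantity is bounded by a constant multiple of the other. Let $\varphi:(\R^n,0)\to(\R^n,0)$ be a bi-Lipschitz germ. By the Arzel\`a--Ascoli theorem there is a sequence $t_i\to0^+$ such that $\varphi(t_iz)/t_i$ and $\varphi^{-1}(t_iz)/t_i$ converge locally uniformly to mutually inverse $L$-Lipschitz maps of $\R^n$. We call the first limit a \emph{tangent map} of $\varphi$. We also use Rademacher's theorem, that Lipschitz maps are differentiable almost everywhere. Any limit of differentials of a bi-Lipschitz map is invertible.

\section{Quadratic models of smooth mappings}

\begin{lem}[\cite{NRT}, \cite{N}]\label{rank}
Let $F,G$ be smooth germs on $(\R^n,0)$ vanishing at $0$. If $|G\circ\varphi|\asymp|F|$ for a bi-Lipschitz germ $\varphi$ of $(\R^n,0)$, then $dF_0$ and $dG_0$ have the same rank.
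\end{lem}
\begin{proof}
A tangent map $\Phi$ of $\varphi$ satisfies $|dG_0\circ\Phi|\asymp|dF_0|$, so it is a homeomorphism between the two kernels.
\end{proof}

\begin{lem}\label{diff}
Suppose that $\psi\circ F=G\circ\varphi$ near $z$, where $F,G$ are smooth, $\varphi$ is $L$-Lipschitz and $\psi$ is differentiable at $F(z)$. Then for every covector $\omega$,
\[
|\omega\circ d\psi_{F(z)}\circ dF_z|\le L\,|\omega\circ dG_{\varphi(z)}|.
\]
\end{lem}
\begin{proof}
The left hand side is the norm of the differential at $z$ of $\omega\circ G\circ\varphi$. The increment of this function between $z$ and $\tilde z$ is at most $(|\omega\circ dG_{\varphi(z)}|+o(1))L|\tilde z-z|$.
\end{proof}

\begin{definition}
i) A quadratic family is a map $Q(x,u)=Q_u(x)=q(x)+B(u)x$, where $q:E\to T$ is homogeneous quadratic and $B:\R^l\to\Hom(E,T)$ is linear. The quadratic model of a normalised germ $(f,u)$ is the $2$-jet of $f$.

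ii) An equivalence from $Q$ to $Q'$ is a bi-Lipschitz homeomorphism of $E\times\R^l$ fixing $0$, of the form $\Phi(x,u)=(X_u(x),U(u))$ with $U$ a bi-Lipschitz homeomorphism of $\R^l$, such that for all $x,\tilde x,u$
\begin{equation}\label{equiv}
L^{-1}|Q_u(x)-Q_u(\tilde x)|\le|Q'(\Phi(x,u))-Q'(\Phi(\tilde x,u))|\le L|Q_u(x)-Q_u(\tilde x)|.
\end{equation}
\end{definition}

Objects attached to $Q'$ carry a prime. We also write $q$ for the symmetric bilinear map with $q(x,x)=q(x)$ and for the induced linear map $S^2E\to T$. The \emph{rank} and \emph{kernel} of $q$ are those of this linear map. A normalised germ is full exactly when every element of $\Hom(E,T)$ has the form $2q(m,\cdot)+B(u)$, and we then call $Q$ full.

By (\ref{equiv}), $X_u$ carries the fibres of $Q_u$ onto those of $Q'_{U(u)}$. By Lemma \ref{rank} it preserves the rank of their differentials.

\begin{prop}\label{model}
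Let $F=(f,u)$ and $G=(g,u)$ be normalised germs and let $\psi\circ F=G\circ\varphi$ be a Lipschitz equivalence. Then any tangent map $\Phi$ of $\varphi$ is an equivalence between their quadratic models.
\end{prop}
\begin{proof}
We have
\[
|G(\varphi(tx,tu))-G(\varphi(t\tilde x,tu))|\le L|f(tx,tu)-f(t\tilde x,tu)|=O(t^2).
\]
Taking the $\R^l$-component and dividing by $t$ shows that the $\R^l$-component of $\Phi$ does not depend on $x$. Taking the $T$-component and dividing by $t^2$ gives the second inequality in (\ref{equiv}), because $f(tz)/t^2\to Q(z)$ and $g(tz)/t^2\to Q'(z)$ locally uniformly. The same argument for $\Phi^{-1}$ gives the first inequality and a Lipschitz inverse for $U$.
\end{proof}

The double points of a quadratic family are governed by the identity
\begin{equation}\label{double}
Q_u(m+d)-Q_u(m-d)=2\bigl(2q(m,d)+B(u)d\bigr).
\end{equation}
For $x\neq0$ define the linear subspace
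\[
\Lambda_x=\{u\in\R^l: B(u)x\in q(E,x)\},
\]
which depends only on $[x]\in\PP(E)$. By (\ref{double}), it consists of the parameters for which the double point $\{x,-x\}$ of $q$ persists up to translation. The next result shows that equivalences respect these subspaces. We will apply the first part to bigerms of immersions and the second to bigerms of folds.

\begin{prop}\label{bigerm}
Let $\Phi=(X,U)$ be an equivalence from $Q$ to $Q'$.
\begin{enumerate}
\item[i)] Suppose that $q(m,d)\neq0$ and $q'(m,d)\ne0$ for all non-zero $m,d\in E$. Then any tangent map $\widehat U$ of $U$ satisfies $\widehat U(\Lambda_x)=\Lambda'_{X_0(x)}$ for all $x\neq0$.
\item[ii)] Suppose that $q$ is a submersion on a dense subset of $E$. Then $U$ is differentiable on a set $\mathcal G\subset\R^l$ of full measure with the following property. If $u_i\in\mathcal G$, $u_i\to0$ and $dU_{u_i}\to A$, then $A(\Lambda_x)\subset\Lambda'_{X_0(x)}$ for every unit vector $x$ such that $X_0(-x)=-X_0(x)$.
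\end{enumerate}
\end{prop}
\begin{proof}
i) By (\ref{double}) the fibres of $q$ and $q'$ are the sets $\{x,-x\}$, so $X_0$ is odd. Let $u\in\Lambda_x$ and choose $m$ with $2q(m,x)+B(u)x=0$. Then $Q_{tu}$ takes the same value at the points $tm\pm x$. Write their images under $X_{tu}$ as $m_t\pm d_t$. By (\ref{equiv}) and (\ref{double}) we have $U(tu)/t\in\Lambda'_{d_t}$, and $d_t\to X_0(x)$ as $t\to0$. Since $q'(\cdot,d)$ is injective for $d\ne0$, its image varies continuously with $d$. Hence $\widehat U(u)\in\Lambda'_{X_0(x)}$. The opposite inclusion follows from the same argument for $\Phi^{-1}$.

ii) Put $F=(Q,u)$ and $G=(Q',u)$. On the set where $|x|\le2$ and $|u|\le1$, comparison with the intermediate point $(x,\tilde u)$ and (\ref{equiv}) give a constant $c$ such that
\[
|Q'(\Phi(x,u))-Q'(\Phi(\tilde x,\tilde u))|\le c|u-\tilde u|+L|Q(x,u)-Q(\tilde x,\tilde u)|.
\]
So $Q'\circ\Phi=Y\circ F$ there, for a Lipschitz map $Y$ on the image of this set. Extend the components of $Y$ to Lipschitz functions on $T\times\R^l$ and put $\Psi=(Y,U)$. Then $\Psi\circ F=G\circ\Phi$ on the set considered. Let $\mathcal G$ consist of those $u$ such that $\Psi$ is differentiable at $(y,u)$ for almost all $y$. It has full measure by the theorems of Rademacher and Fubini.

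Take $u_i$, $A$ and $x$ as in the statement and put $x'=X_0(x)$. Let $\hat x$ be a point near $x$ at which $q$ is a submersion, so that it is also one at $-\hat x$. Choose $y_i\to q(\hat x)$ with $\Psi$ differentiable at $(y_i,u_i)$. For large $i$ there are points $x_i^\pm\to\pm\hat x$ with $Q(x_i^\pm,u_i)=y_i$. Apply Lemma \ref{diff} at both points $(x_i^\pm,u_i)$, let $i\to\infty$, and then let $\hat x\to x$. Since $d\Psi$ is bounded, passing to subsequences yields a single linear map $\widetilde A$, whose $\R^l$-component is $(y,u)\mapsto Au$, such that
\[
|\omega\circ\widetilde A\circ dF_{(\pm x,0)}|\le L|\omega\circ dG_{(\pm x',0)}|
\]
for both signs and all $\omega$. Thus $\widetilde A$ sends the image of $dF_{(\pm x,0)}$ into that of $dG_{(\pm x',0)}$.

If $u\in\Lambda_x$, then $(0,u)$ lies in the images of both $dF_{(x,0)}$ and $dF_{(-x,0)}$. Writing $\widetilde A(0,u)=(y,Au)$, we obtain $m_+,m_-\in E$ with
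\[
y=2q'(m_+,x')+B'(Au)x'=-2q'(m_-,x')-B'(Au)x'.
\]
Therefore $B'(Au)x'=-q'(m_++m_-,x')$, that is, $Au\in\Lambda'_{x'}$.
\end{proof}

\section{New invariants}

We now treat the strata responsible for the values of $\sigma(k)$. The number $l$ of parameters is arbitrary throughout. A form is called non-singular if it has no critical point over $\C$ other than the origin.

\subsection{Hypersurface singularities}

\begin{prop}\label{hyper}
Let $F=(f,u)$ and $G=(g,u)$ be Lipschitz equivalent normalised germs with $b=1$. Put $f_0=f(\cdot,0)$ and $g_0=g(\cdot,0)$.
\begin{enumerate}
\item[i)] The functions $f_0,g_0$ have the same order, and their Hessians at $0$ have the same rank.
\item[ii)] Let $(e,\delta)=(3,3)$ or $(2,4)$ and write $x=(v,w)\in\R^e\times\R^{a-e}$. Suppose that $F$ is full and
\[
f_0=C(v)+R(v)+\textstyle\sum\pm w_i^2,\qquad g_0=C'(v)+R'(v)+\sum\pm w_i^2,
\]
where $C,C'$ are non-singular forms of degree $\delta$ and $R,R'$ have order greater than $\delta$. If $\delta=4$, suppose that $C'$ is a product of real linear forms. Then $C\circ M=\kappa C'$ for some $M\in GL_e(\R)$ and $\kappa\neq0$.
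\end{enumerate}
\end{prop}
\begin{proof}
Let $\psi\circ F=G\circ\varphi$ and let $(X,U)$ be a tangent map of $\varphi$.

i) The homeomorphism $X_0$ matches the critical sets of $q$ and $q'$, which are the kernels of the Hessians. If $\varphi(x,0)=(x',u')$, then $u'$ and $g(x',u')$ are $O(|f_0(x)|)$, and hence so is $g_0(x')$. If $g_0$ had smaller order than $f_0$, rescaling would show that its initial form vanishes on $X_0(E)=E$, which is absurd. By symmetry the orders agree.

ii) Choose points $y_i\to0$ at which $\psi$ is differentiable and such that $d\psi_{y_i}$ tends to a limit $A$. Let $x'$ be a small zero of $g_0$ with $\nabla g_0(x')\neq0$. Then $\varphi^{-1}(x',0)=(x,0)$ with $f_0(x)=0$. By Lemma \ref{rank}, $F$ is a submersion at $(x,0)$, so the $y_i$ have preimages tending to $(x,0)$. Lemma \ref{diff} gives, in the limit,
\[
|\omega\circ A\circ dF_{(x,0)}|\le L|\omega\circ dG_{(x',0)}|.
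\]
Take $\omega=(1,-\partial_ug(x',0))$ and write $\omega\circ A=(c(x'),\mu(x'))$. Here $c$ and $\mu$ are smooth on a neighbourhood of $0$ in $E$. The inequality implies
\begin{equation}\label{est}
|c(x')\nabla f_0(x)|\le L|\nabla g_0(x')|,\qquad |c(x')\partial_uf(x,0)+\mu(x')|\le L|\nabla g_0(x')|.
\end{equation}

Let $v\ne0$ be a real zero of $C'$. The implicit function theorem provides zeros $x'_t=(tv+O(t^2),0)$ of $g_0$, for small $t>0$, at which $\nabla g_0$ is non-zero and $O(t^{\delta-1})$. Let $x_t=(v_t,w_t)=O(t)$ be the corresponding zeros of $f_0$. Letting $t\to0$ in (\ref{est}) gives $\mu(0)=0$, so $c(0)\neq0$ because $A$ is invertible. The first estimate now gives $w_t=O(t^{\delta-1})$.

Consequently $\partial_uf(x_t,0)=B_1v_t+O(t^2)$, where $B_1=\partial_v\partial_uf(0)$ is injective by fullness. By the second estimate this equals $-\mu(x_t')/c(x_t')+O(t^2)$. Hence
\[
v_t=tMv+O(t^2)
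\]
for a linear map $M:\R^e\to\R^e$ which does not depend on $v$. As $2(\delta-1)\geq\delta+1$, the equation $f_0(x_t)=0$ gives $C(Mv)=0$. As $\varphi$ is Lipschitz, $|v-\tilde v|\le L|Mv-M\tilde v|$ for any real zeros $v,\tilde v$ of $C'$.

The form $C'$ is square-free and its real zeros are Zariski dense in its complex zeros, so $C\circ M=\kappa C'$ for some $\kappa$. If $\kappa=0$, the image of $M$ is a linear subspace of $\{C=0\}$ and so has dimension at most one. This is impossible, since $M$ is injective on a union of two lines. Thus $\kappa\neq0$. Finally, a non-zero vector in $\ker M$ would be a critical point of $C'$.
\end{proof}

\subsection{Two quadrics in four variables}

\begin{prop}\label{pencil}
Let $Q,Q'$ be equivalent full quadratic families with $(a,b)=(4,2)$ and
\[
q=\sum_{i=1}^4\epsilon_ix_i^2\,(1,\alpha_i),\qquad q'=\sum_{i=1}^4\epsilon'_ix_i^2\,(1,\alpha'_i),\qquad \epsilon_i,\epsilon_i'=\pm1.
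\]
Suppose that $\alpha_1<\alpha_2<\alpha_3<\alpha_4$, that $\epsilon_1=-\epsilon_2$ and that the $\alpha_i'$ are distinct. Then
\[
j=\frac{(\alpha_3-\alpha_2)(\alpha_4-\alpha_1)}{(\alpha_3-\alpha_1)(\alpha_4-\alpha_2)}\in(0,1)
\]
is the absolute value of the cross-ratio of the $\alpha_i'$, taken in some order.
\end{prop}
\begin{proof}
We may translate $x$ by a linear function of $u$, discard terms in $u$ alone and change $u$ linearly. By fullness this takes $Q$ to the form
\[
Q_u(x)=\Bigl(\sum\epsilon_ix_i^2,\ \sum\epsilon_i(\alpha_ix_i^2+2u_ix_i)\Bigr),
\]
in which $u_5,\dots,u_l$ do not appear. We do the same for $Q'$.

The critical set of $q$, and of $q'$, is the union of the four axes. Two distinct points of it have the same image only if they are opposite. So $X_0$ permutes the axes and is odd on them, and we renumber the coordinates of $Q'$ to make the permutation trivial. For the basis vector $e_i$ we have $\Lambda_{e_i}=\Lambda'_{e_i}=\{u_i=0\}$. By Proposition \ref{bigerm} ii), if $i\le4$ and $\nu\ne i$ then $\partial U_i/\partial u_\nu\to0$ as $u\to0$ in $\mathcal G$. A tangent map of $U$ therefore satisfies
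\[
\widehat U_i(u)=\phi_i(u_i),\qquad i=1,\dots,4.
\]
It maps the hyperplane $\{u_i=0\}$ into itself, and onto itself since the image is closed and open. Comparing distances to this hyperplane gives $|\phi_i(s)|\asymp|s|$.

Next we describe the critical set $\Sigma_u$ of $Q_u$. A point $x$ belongs to it if and only if $x=0$ or there is $\tau\in\R$ with $(\tau-\alpha_i)x_i=u_i$ for all $i\le 4$. Let $I=\{i\le4:u_i=0\}$ and suppose $|I|<4$. Then $\Sigma_u$ consists of the closed embedded curve
\[
c(\tau)=\sum_{\nu\notin I}\frac{u_\nu}{\tau-\alpha_\nu}\,e_\nu,\qquad \tau\in\R\PP^1\setminus\{\alpha_\nu:\nu\notin I\},
\]
and the disjoint lines $c(\alpha_i)+\R e_i$, $i\in I$, each of which crosses the curve once. So $\Sigma_u$ fails to be a topological manifold at exactly $|I|$ points. If $|I|=4$ there is one such point.

Call a crossing $x_*$ \emph{flat} if $|Q_u(x)-Q_u(x_*)|=o(|x-x_*|)$ as $x\to x_*$ in $\Sigma_u$. At $c(\alpha_i)$ the derivative of $Q_u$ along the line vanishes, while
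\[
\frac{d}{d\tau}Q_u(c(\tau))=-2\sum_{\nu\notin I}\frac{\epsilon_\nu u_\nu^2}{(\tau-\alpha_\nu)^3}\;(1,\tau).
\]
So the crossing is flat exactly when this sum vanishes at $\tau=\alpha_i$. Let $Z$ be the cone of those $u$ for which there are exactly two crossings, at least one of them flat. By (\ref{equiv}), $U(Z)=Z'$. Hence $\widehat U(Z)$ lies in the closure of $Z'$.

For $i=3,4$ put $\rho_i=|(\alpha_i-\alpha_2)/(\alpha_i-\alpha_1)|^{3/2}$, and define $\rho_i'$ likewise. Our assumptions on order and signs give $(s,\rho_is,0,\dots,0)\in Z$ for all $s>0$. A point in the closure of $Z'$ with $u_1u_2\neq0$ has $|u_2/u_1|\in\{\rho_3',\rho_4'\}$. So $|\phi_2(\rho_is)/\phi_1(s)|$ belongs to $\{\rho_3',\rho_4'\}$, and by continuity it is independent of $s>0$. With $\rho=\rho_3/\rho_4=j^{3/2}$ we obtain
\[
|\phi_2(\rho s)|=\rho'|\phi_2(s)|\quad(s>0),\qquad\text{where }\rho'\in\{1,\rho_3'/\rho_4',\rho_4'/\rho_3'\}.
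\]
Iterating and using $|\phi_2(s)|\asymp s$ gives $\rho'=\rho$. Since $\rho\neq1$, the result follows.
\end{proof}

\subsection{Nets of conics}

Call a homogeneous quadratic map $q:\R^3\to\R^3$ a \emph{regular net} if it has rank $3$, has no real zero other than $0$, and the following two cubic forms are non-singular: its Jacobian $\det dq$, and the restriction of the determinant to $\ker q\subset S^2\R^3$. These are open conditions.

\begin{prop}\label{net}
Let $Q,Q'$ be equivalent full quadratic families with $a=3$ and $b\ge3$. Suppose that the first three components of $q$, and those of $q'$, form regular nets. If $q$ has rank $3$ then so does $q'$, and the Jacobians of the two nets define isomorphic complex plane cubics.
\end{prop}
\begin{proof}
Let $H,H'\subset E$ be the real zero cones of the Jacobians. Each contains infinitely many lines through $0$, and meets every plane through $0$ in at most three of them. The differential of a regular net has rank $2$ at each non-trivial complex zero of its Jacobian, since otherwise the Jacobian would be singular.

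\emph{Step 1: $q'$ has rank $3$.} Let $D(q)$ be the union of the fibres of $q$ with more than two points, so that $X_0(D(q))=D(q')$. By (\ref{double}),
\[
D(q)=\{m+d:\ m,d\neq0,\ q(m,d)=0\}.
\]
For every non-zero $d\in H$ there is $m\neq0$ with $q(m,d)=0$, and $m,d$ are independent because $q(d)\neq0$. So the semialgebraic set $D(q)$ contains dense subsets of infinitely many planes, and has non-empty interior.

If $q'$ had rank greater than $3$, its kernel would be a proper subspace of the kernel of its net. A non-singular cubic contains no line, so up to scale this subspace would contain only finitely many products $m\cdot d$. Then $D(q')$ would lie in finitely many planes, a contradiction.

\emph{Step 2: reduction to $b=3$.} Let $T_1=q(S^2E)$ and $V=\{u:B(u)E\subset T_1\}$. The double point set of $Q_u$ is
\[
\{m+d:\ d\neq0,\ 2q(m,d)+B(u)d=0\}.
\]
If $u\in V$, the equation has a unique solution $m(d)$ for $d\notin H$, smooth and homogeneous of degree $0$. The map $d\mapsto d+m(d)$ is a local diffeomorphism far enough along any ray outside $H$, so the double point set has interior.

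If $u\notin V$, then $d$ is confined to a plane. It determines $m$, except on at most three lines, where $m$ can vary in a line. The double point set then has dimension at most $2$. It follows that $U(V)=V'$. The restricted families $E\times V\to T_1$ and $E\times V'\to T_1'$ are full and equivalent, so we may assume $b=3$.

\emph{Step 3: the cubics.} Let $x\in H$ be non-zero and write $X_0(\pm x)=m\pm d$. These points lie in $H'$, are distinct and have the same image, so $d\neq0$ and $q'(m,d)=0$. If $m\neq0$, then $m,d,m+d,m-d$ span four distinct coplanar lines of $H'$, which is impossible. Thus $X_0(-x)=-X_0(x)$. By Proposition \ref{bigerm} ii) there is an invertible linear map $A$ with $A(\Lambda_x)\subset\Lambda'_{X_0(x)}$ for all unit vectors $x\in H$.

For a point $[x]$ of the complex Jacobian cubic, let $\nu_x$ span the annihilator of the image of $dq_x$. The map $[x]\mapsto[\nu_x\otimes x]$ embeds the cubic in $\PP(\Hom(E,T)^*_\C)$, being a graph followed by the Segre embedding. Each $\nu_x\otimes x$ annihilates all the maps $q(m,\cdot)$, and by fullness the transpose $B^*$ is injective on the space of functionals with this property. Hence $[x]\mapsto[B^*(\nu_x\otimes x)]$ is an isomorphism of the cubic onto a curve $\Gamma\subset\PP((\C^l)^*)$.

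For real $x$, the subspace $\Lambda_x$ is the hyperplane defined by $B^*(\nu_x\otimes x)$. So $(A^*)^{-1}$ takes infinitely many points of $\Gamma$ into $\Gamma'$. Both curves are irreducible, so it takes $\Gamma$ onto $\Gamma'$.
\end{proof}

\subsection{Eight quadrics in four variables}

We regard the elements of $S^2E$ as quadratic forms on $E^*$.

\begin{prop}\label{eight}
Let $Q,Q'$ be equivalent full quadratic families with $a=4$ and $b\ge8$. Suppose that $\mathcal P=\ker q$ and $\mathcal P'=\ker q'$ contain no product of two non-zero vectors of $E$, and that $\dim\mathcal P'\le2$. Suppose also that $\mathcal P$ is a pencil defining a smooth complete intersection curve $\Gamma\subset\PP(E_\C^*)$ with a real point. Then a linear automorphism of $E$ takes $\mathcal P$ onto $\mathcal P'$.
\end{prop}
\begin{proof}
By Proposition \ref{bigerm} i) there is a homeomorphism of $\R^l$ taking each $\Lambda_x$ onto $\Lambda'_{X_0(x)}$. It preserves the dimensions of their intersections, which we now compute. By fullness, the codimension of $\Lambda_{d_1}\cap\dots\cap\Lambda_{d_s}$ equals that of
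\[
\{\beta\in\Hom(E,T):\ \beta d_i\in q(E,d_i)\text{ for all }i\}.
\]
For linearly independent $d_i$ this is $s(b-4)$. In particular $\Lambda_x$ determines $[x]$, and $[x]\mapsto[X_0(x)]$ is a well defined bijection $\theta$ of $\PP(E)$.

Three distinct collinear points can be represented by $d_1,d_2$ and $d_3=d_1+d_2$, spanning a plane $\Pi$. The conditions say that $\beta d_i=q(m_i,d_i)$ for unique vectors $m_i$, and these are subject only to
\[
(m_1-m_3)\cdot d_1+(m_2-m_3)\cdot d_2\in\mathcal P.
\]
The map $(v_1,v_2)\mapsto v_1\cdot d_1+v_2\cdot d_2$ has one-dimensional kernel and image $\Pi\cdot E$. So the admissible restrictions $\beta|_\Pi$ form a space of dimension $5+\dim(\mathcal P\cap\Pi\cdot E)$, and the codimension is
\begin{equation}\label{codim}
2b-5-\dim(\mathcal P\cap\Pi\cdot E).
\end{equation}
This is less than $3(b-4)$ because $b\ge8$. Therefore $\theta$ and $\theta^{-1}$ preserve collinearity, and by the fundamental theorem of real projective geometry $\theta$ comes from a linear map. After a linear change of coordinates for $Q'$ we may assume that $\theta$ is the identity.

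The space $\Pi\cdot E$ consists of the forms vanishing on the line $\PP(\Pi^\perp)$. So (\ref{codim}) shows that a real line lies on a quadric of $\mathcal P$ if and only if it lies on a quadric of $\mathcal P'$. Fix a real point $c\in\Gamma$. The chord joining $c$ to another real point of $\Gamma$ lies on a quadric of $\mathcal P$, as we see by imposing vanishing at a third point. Hence it lies on a quadric of $\mathcal P'$, which passes through $c$.

No single quadric contains all these chords. Indeed, the real points are Zariski dense in $\Gamma$, so such a quadric would contain $\Gamma$ and belong to $\mathcal P$. It would also be singular at $c$, because the chords span the space, and this contradicts the smoothness of the complete intersection. So at least two independent members of $\mathcal P'$ vanish at $c$. As $c$ was arbitrary, $\mathcal P'$ has dimension $2$ and vanishes on $\Gamma$. Thus $\mathcal P'=\mathcal P$.
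\end{proof}

\section{Density of Lipschitz stable mappings}

We first collect the results of \S4 in a single statement, Proposition \ref{strata}. Proposition \ref{global} passes from germs to mappings, and Theorem \ref{main} gives the conclusion.

\begin{definition}\label{rigid}
A rigid stratum is a submanifold $W\subset J^r(a,b)$ of jets without linear part, together with a point $h_0\in W$ and a smooth function $j:W\to\R$ with $dj_{h_0}\neq0$, such that:
\begin{enumerate}
\item[i)] the derivatives $\partial h_0/\partial x_1,\dots,\partial h_0/\partial x_a$ are linearly independent modulo $T_{h_0}W$;
\item[ii)] there is a neighbourhood $\Omega$ of $h_0$ in $J^r(a,b)$ such that, if two full prepared germs with reduced jets $h\in W\cap\Omega$ and $h'\in\Omega$ are Lipschitz equivalent, then $h'\in W$ and $j(h')=j(h)$.
\end{enumerate}
\end{definition}

\begin{prop}\label{strata}
For every integer $k$ there is a rigid stratum of codimension $\sigma(k)$ with $b-a=k$.
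\end{prop}
\begin{proof}
In each case $W$ is a small neighbourhood of $h_0$ in the set described. In checking ii), Lemma \ref{rank} shows that $h'$ has no linear part. So both germs can be normalised, and their quadratic models are equivalent by Proposition \ref{model}.

\emph{Case $k\le-3$.} Take $(a,b,r)=(1-k,1,3)$. The jets without linear part whose quadratic part has rank $a-3$ form a submanifold of codimension $a+6=7-k$. Let $j$ be the $j$-invariant of the cubic part restricted to the kernel of the Hessian. Take $h_0=C(v)+\sum w_i^2$, where $C$ is a non-singular ternary cubic at which $dj\neq0$. Elements of $T_{h_0}W$ have no linear terms and no quadratic terms in $v$ alone, which gives i). Proposition \ref{hyper} i) gives $h'\in W$, and then the splitting lemma and Proposition \ref{hyper} ii) give $j(h')=j(h)$.

\emph{Case $k=-1$.} Take $(a,b,r)=(2,1,4)$. The quartic forms have codimension $2+3+4=9$. Let $j$ be the $j$-invariant of the four roots, and let $h_0$ have distinct real roots and $dj_{h_0}\neq0$. Its two derivatives are independent cubics, which gives i). Proposition \ref{hyper} gives ii).

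In the other cases $r=2$ and $h_0$ is a quadratic map with $h_0(m,\cdot)\neq0$ for $m\neq0$, so i) holds.

\emph{Case $k=-2$.} Take $(a,b)=(4,2)$. The homogeneous quadratic maps have codimension $8$. Let $h_0$ be the map $q$ of Proposition \ref{pencil} with $\alpha=(1,2,3,4)$ and $\epsilon=(1,-1,1,1)$. Nearby pairs of forms can be diagonalised with the same signs and nearby $\alpha_i$. So the cross-ratio $j$ of that proposition is a submersion near $h_0$, with $j(h_0)=3/4$. The six cross-ratios of $\alpha$ have the distinct absolute values $3/4,4/3,1/4,4,3,1/3$. For small $\Omega$, Proposition \ref{pencil} therefore gives ii).

\emph{Case $0\le k\le3$.} Take $(a,b)=(3,3+k)$. The quadratic maps of rank $3$ have codimension $3b+3(b-3)=6k+9$. Let
\[
h_0=(x_1^2+2\lambda x_2x_3,\ x_2^2+2\lambda x_1x_3,\ x_3^2+2\lambda x_1x_2,\ 0,\dots,0).
\]
The Jacobian of the net and the determinant on its kernel are multiples of the Hesse cubic $x_1^3+x_2^3+x_3^3+tx_1x_2x_3$, with $t=-(1+2\lambda^3)/\lambda^2$ and $t=(1-4\lambda^3)/\lambda$ respectively. So the net is regular for small $\lambda\neq0$. The $j$-invariant of its Jacobian is a non-constant rational function of $\lambda$, and we choose $\lambda$ where its derivative is non-zero. Proposition \ref{net} gives ii).

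\emph{Case $k\ge4$.} Take $(a,b)=(4,4+k)$. The quadratic maps of rank $8$ have codimension $4b+2(b-8)=6k+8$. Let $h_0$ have kernel spanned by
\[
e_1^2-e_2^2+e_3^2+e_4^2\quad\text{and}\quad -e_2^2+2e_3^2+\lambda e_4^2,\qquad\lambda\neq0,1,2.
\]
Every non-zero member of this pencil has rank at least $3$. Its base curve is smooth and contains $(1:\sqrt2:1:0)$. Let $j$ be the $j$-invariant of the four singular members of the kernel, and choose $\lambda$ so that $dj\neq0$. The hypotheses of Proposition \ref{eight} hold for $h\in W$ and $h'$ close to $h_0$, which gives ii).
\end{proof}

\begin{prop}\label{global}
Suppose that there is a rigid stratum of codimension $\sigma\le n$ with $b-a=p-n$. Then every proper homotopy class in $C^\infty_{pr}(N,P)$ contains a non-empty open set $\mathcal U$ such that every non-empty open subset of $\mathcal U$ meets uncountably many Lipschitz equivalence classes.
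\end{prop}
\begin{proof}
Shrink $\Omega$ so that it is open, $W\cap\Omega$ is the zero set of a submersion $\pi:\Omega\to\R^\sigma$, and $dj\neq0$ on $W\cap\Omega$. Choose a smooth curve $h_s$ in $W$ through $h_0$ with $j(h_s)=j(h_0)+s$. Choose $\gamma_1,\dots,\gamma_{\sigma-a}$ completing the $\partial h_0/\partial x_i$ to a basis of $J^r(a,b)/T_{h_0}W$. With $u=(v,w)\in\R^{\sigma-a}\times\R^{n-\sigma}$, put
\[
F(x,u)=\Bigl(h_{-|w|^2}(x)+\sum v_i\gamma_i(x),\ u\Bigr).
\]
The map $\pi\circ J_F$ vanishes on $\{x=0,v=0\}$, and its derivative with respect to $(x,v)$ is invertible at $0$. Choose a product $K=K_1\times K_2$ of small closed balls about $0$, in the variables $(x,v)$ and $w$, such that $F$ is full on $K$, $J_F(K)\subset\Omega$, and $\pi\circ J_F$ embeds each $K_1\times\{w\}$. If $n=\sigma$ then $K_2$ is a point.

Let $G$ be prepared and $C^{r+1}$-close to $F$ on $K$. Then $G$ is full on $K$ and $J_G(K)\subset\Omega$. Moreover $K\cap J_G^{-1}(W)$ is the graph of a map from $K_2$ to the interior of $K_1$, which depends continuously on $G$. Let $M(G)$ be the maximum of $j\circ J_G$ on this graph. It is continuous in $G$. For $G=F$ the function being maximised is $j(h_0)-|w|^2$, so for $G$ close to $F$ the maximum is attained in the interior $K^\circ$.

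Given a proper mapping, we can modify it inside a coordinate ball so that in suitable charts it equals $F$ near $K$. Let $\mathcal U$ be a small neighbourhood of the result, and let $g\in\mathcal U$. Take $x$ and the last $n-a$ components of $g$ as source coordinates. In this chart $g$ is a prepared map $G$ as above, and we use the chart to regard $K$ as a subset of $N$.

Let $M(G)$ be attained at $(x_*,u_*)$. Choose a smooth curve $\tilde h_s$ in $W$ with $\tilde h_0=J_G(x_*,u_*)$ and $j(\tilde h_s)=M(G)+s$. Add $(\tilde h_s-\tilde h_0)(x-x_*)$ to the first $b$ components of $G$, cutting it off outside a neighbourhood of $K$. This gives a path $g_s$ of proper mappings with $g_0=g$, whose local forms satisfy $M(G_s)\ge M(G)+s$. So $M(G_s)$ takes uncountably many values on any interval $[0,\varepsilon]$.

It remains to show that the $g_s$ equivalent to a fixed mapping $f$ account for only countably many of these values. For each such $s$ choose a Lipschitz equivalence $\psi_s\circ g_s=f\circ\varphi_s$ and a point $z_s\in K^\circ$ where $M(G_s)$ is attained. From a fixed countable basis of the topology of $N$ choose $O_s$ with
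\[
\varphi_s(z_s)\in O_s\subset\varphi_s(K^\circ).
\]
Suppose $O_s=O_t$. Then $z=\varphi_s^{-1}\varphi_t(z_t)$ lies in $K^\circ$, and the germ of $G_s$ at $z$ is Lipschitz equivalent to that of $G_t$ at $z_t$. By Definition \ref{rigid} ii), $J_{G_s}(z)\in W$ and $j(J_{G_s}(z))=M(G_t)$. Hence $M(G_t)\le M(G_s)$, and by symmetry they are equal. So $M(G_s)$ is determined by $O_s$.
\end{proof}

We arrive at the main result.

\begin{teo}\label{main}
The Lipschitz stable mappings are dense in $C^\infty_{pr}(N,P)$ if and only if $(n,p)$ is in Mather's nice dimensions. For every other pair, including those in the boundary, each proper homotopy class contains a non-empty open set with no Lipschitz stable mapping.
\end{teo}
\begin{proof}
If $n<\sigma(p-n)$, stable mappings are dense by Mather's theorem, and they are Lipschitz stable. If $n\ge\sigma(p-n)$, apply Propositions \ref{strata} and \ref{global}. No mapping in $\mathcal U$ has a neighbourhood contained in one Lipschitz equivalence class.
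\end{proof}

\begin{rem}
The homeomorphisms were not assumed to be subanalytic, close to the identity, or continuous in the perturbation. So non-density also holds for every stronger notion of stability. In particular we recover the non-density of $C^1$ stable mappings outside the nice dimensions (\cite{dPW}).
\end{rem}

\section{Lipschitz stable mappings from $\R^8$ to $\R^6$}

Proposition \ref{pencil} used the real singular members of a pencil. We now show that for certain pencils without real singular members the cross-ratio is not a Lipschitz invariant. As in \cite{ORW}, $N\mathcal A_e$ denotes the normal space of a multigerm, whose dimension is the $\mathcal A_e$-codimension, and $\widetilde\tau$ denotes the tangent space to the analytic stratum. The multigerm of a map over a point is taken along the critical points in the fibre.

Let $f_u(x)$ be an analytic family of maps whose critical set is proper over the parameter space and finite over the target. Call it \emph{versal at $u$} if $f_u$ has finitely many non-stable multigerms and the derivatives $\partial f/\partial u_i$ span the direct sum of their spaces $N\mathcal A_e$. We use three standard consequences of the preparation theorem (see \cite{Ma}, \cite{MN}).
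\begin{enumerate}
\item[a)] Versality is an open condition, also with respect to additional parameters.
\item[b)] Over a versal parameter value, the multigerms of $(x,u)\mapsto(f_u(x),u)$ are stable.
\item[c)] If the family depends on a further parameter $\lambda$ and is versal in $u$ at $(u_0,\lambda_0)$, then for $(u,\lambda)$ near this point there are smooth $\xi(x,u,\lambda)$, $\upsilon(u,\lambda)$ and $\eta(y,u,\lambda)$ with
\begin{equation}\label{hom}
\partial_\lambda f+D_xf\cdot\xi+D_uf\cdot\upsilon=\eta(f,u,\lambda).
\end{equation}
\end{enumerate}
For c), the preparation theorem solves (\ref{hom}) at all the non-stable multigerms with a common $\upsilon$. Stability solves it with this $\upsilon$ at the others, and partitions of unity join the solutions.

We begin with maps between surfaces. Let $S$ be the space of real quintic forms in $\tau=(\tau_0,\tau_1)$. On the unit circle each is uniquely $\re(\gamma e^{i\theta}+\alpha e^{3i\theta}+\beta e^{5i\theta})$. Let $\mathcal H\cong\C^2$ be the subspace $\gamma=0$. Put $D_\lambda=(\tau_1^2+\tau_0^2)(\tau_1^2+\lambda^2\tau_0^2)$. For $\lambda$ near $1$, $\mathcal H$ is a complement in $S$ to the multiples of $D_\lambda$. For $R\in S$ let $g_R$ be the projection to $\R^2$ of the surface
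\[
\{([\tau],y)\in\R\PP^1\times\R^2:\ R+(\tau_1y_1-\tau_0y_2)D_\lambda=0\}.
\]
In the chart $\tau_0=1$, $\tau_1=t$, it is $(t,y_1)\mapsto(y_1,ty_1+R/D_\lambda)$. Adding a multiple of $D_\lambda$ to $R$ only translates the target.

\begin{lem}\label{quintic}
For $\lambda$ close to $1$, the family $(g_R)_{R\in\mathcal H}$ is versal at every $R\neq0$.
\end{lem}
\begin{proof}
By a), homogeneity and compactness of the unit sphere of $\mathcal H$, we may assume $\lambda=1$. The construction is then invariant under rotations. The critical points of $g_R$ over $y$ are the multiple real roots of the quintic $R+(\tau_1y_1-\tau_0y_2)D_1$. At distinct roots the images of the differential are distinct lines. Roots of multiplicity $2,3,4$ give a fold, a cusp and a swallowtail. A root of multiplicity $5$ gives, after a rotation and a translation,
\[
\bigl(y_1,\ ty_1+ct^5(1+t^2)^{-2}\bigr)=\bigl(y_1,\ ty_1+ct^5-2ct^7+\cdots\bigr),\qquad c\neq0.
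\]
This is the $7$-determined butterfly $(x,xy+y^5\pm y^7)$ of \cite{Ri}. So the non-stable multigerms occur at the quintics $\pm\ell_1^4\ell_2$, $\pm\ell_1^3\ell_2^2$ and $\ell_1^5$, with $\ell_1,\ell_2$ independent real linear forms. They are the swallowtail, the cusp with a transverse fold, and the butterfly, of $\mathcal A_e$-codimensions $1,1,2$ (\cite{Ri}, \cite{OA}).

The total map of the family is the projection $\{([\tau],R):R(\tau)=0\}\to S$. It is stable over $S\setminus\{0\}$, and the three sets of quintics above are analytic strata, of dimensions $3,3,2$. The kernel of $\mathcal H\to N\mathcal A_e$ at such a multigerm lies in the projection of $\widetilde\tau$ to $\mathcal H$. Since $\dim\mathcal H=4$, the map is onto and its kernel equals this projection. It remains to prove that the projected strata have regular intersection.

Consider a non-zero multiple of $\cos^{5-\nu}(\theta-\theta_1)\cos^\nu(\theta-\theta_2)$, with $\nu=1$ or $2$, and put $\zeta=e^{i\phi}=e^{2i(\theta_2-\theta_1)}$. The butterfly corresponds to $\zeta=1$. Expanding, $\beta$ is a non-zero real multiple of $e^{-i(5-\nu)\theta_1-i\nu\theta_2}$, and $\alpha/\beta=e^{2i\theta_1}(5-\nu+\nu\zeta)$. So $\nu,\zeta,\alpha,\beta$ determine the quintic. The functions $r=|\alpha/\beta|$ and $\vartheta=\arg(\alpha^5/\beta^3)$ on $\mathcal H$ take the values
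\[
r=|5-\nu+\nu\zeta|,\qquad\vartheta_\nu=5\arg(5-\nu+\nu\zeta)-\nu\phi.
\]
As $\zeta$ varies these describe a closed curve $C_\nu$ in $\R\times(\R/2\pi\mathbb Z)$, and replacing $\phi$ by $-\phi$ changes the sign of $\vartheta_\nu$. As $\phi$ goes from $0$ to $\pi$, $r$ decreases from $5$ to $c=5-2\nu$ and $\vartheta_\nu$ goes from $0$ to $-\nu\pi$. Differentiating,
\[
\frac{d\vartheta_\nu}{d\phi}=\frac{c(r^2-25)}{2r^2},\qquad
\frac{d\vartheta_\nu}{dr}=\frac{c\sqrt{25-r^2}}{r\sqrt{r^2-c^2}}.
\]
The last expression is positive and increases with $c$. Hence $0<|\vartheta_2|<|\vartheta_1|\le\pi$ for $3\le r<5$. It follows that $C_1$ has no double point and meets $C_2$ only at $\zeta=1$. The curve $C_2$ has just one double point, where $\vartheta_2=\pm\pi$, and its two branches there have opposite non-zero slopes.

Thus $g_R$ has at most one non-stable multigerm, unless it has exactly two, each a cusp with a transverse fold. In that case the two kernels are distinct hyperplanes of $\mathcal H$. This proves versality.
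\end{proof}

Identify $\R^4$ with $\C^2$. For $\lambda>1$ put $\kappa_1=i$, $\kappa_2=\lambda i$ and
\[
Q^\lambda=(Q_1,Q_2)=\Bigl(\re\sum_{\nu=1}^2x_\nu^2,\ \re\sum_{\nu=1}^2(\kappa_\nu x_\nu^2+2u_\nu x_\nu)\Bigr),\qquad x,u\in\C^2.
\]
Let $F_\lambda=(Q^\lambda,u):\R^8\to\R^6$. The family $Q^\lambda$ is full, and the singular members of its pencil $q$ correspond to $\pm i,\pm\lambda i$. None is real, so $q$ is a submersion off the origin. Their cross-ratio $(\lambda-1)^2/(\lambda+1)^2$ has non-zero derivative. Fix $\lambda_0>1$ for which Lemma \ref{quintic} holds.

\begin{lem}\label{fields}
There is an open interval $I\ni\lambda_0$ such that, for $\lambda\in I$, the family $Q^\lambda$ is versal at all $u\neq0$, and equation (\ref{hom}) for $Q^\lambda$ has a locally Lipschitz solution defined for all $x,u,y$ and $\lambda\in I$.
\end{lem}
\begin{proof}
The function $\tau_0Q_2-\tau_1Q_1$ of $x$ has a quadratic part of signature $(2,2)$. Its only critical point $x(\tau)$ is given by $x_\nu=\tau_0u_\nu/(\tau_1-\kappa_\nu\tau_0)$, and the critical value is
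\[
\re\sum\frac{\tau_0^2u_\nu^2}{\tau_1-\kappa_\nu\tau_0}=\frac{R_u}{D_\lambda},\qquad R_u\in S.
\]
By partial fractions, $(u_1^2,u_2^2)\mapsto R_u$ induces a real linear isomorphism from $\C^2$ to $S$ modulo the multiples of $D_\lambda$. For $u\neq0$ the map $[\tau]\mapsto x(\tau)$ is injective, so $D_xQ$ has rank one at the critical points.

Near a critical point we may assume, after a linear change in the target, that $\tau=(1,t)$. Then $dQ_1\neq0$. Write the quadratic part of $Q_2-tQ_1$ as $\ell_1\ell_2+\ell_3\ell_4$, with linear coordinates $\ell_i$ depending analytically on $(t,\lambda)$ and numbered so that $\partial Q_1/\partial\ell_2\neq0$. Differentiating the equation of the critical point gives $\ell_1(dx/dt)=\partial Q_1/\partial\ell_2$. So $\ell_1(x-x(t))=0$ defines $t$ as a function of $x$, and
\[
t,\quad y_1=Q_1,\quad w_1=\ell_3(x-x(t)),\quad w_2=\ell_4(x-x(t))
\]
are local coordinates. In them $Q=(y_1,\ ty_1+R_u/D_\lambda+w_1w_2)$.

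Hence the multigerms of $Q_u$ are quadratic suspensions of those of $g_{R_u}$, compatibly with the parameters, and have the same normal spaces. If $u_1u_2\neq0$, squaring is a local diffeomorphism and versality follows from Lemma \ref{quintic}. If exactly one $u_\nu$ vanishes, all the quintics involved have a definite quadratic factor, so all the multigerms are stable.

By c) and a partition of unity on the sphere, we obtain a smooth solution of (\ref{hom}) for $|u|=1$ and $\lambda$ in a small interval $I$. For these parameters the critical points lie in a compact subset of some ball $|x|<\rho$. Multiply $\eta$ by a compactly supported function of $y$ equal to $1$ near the critical values. Off the critical set, (\ref{hom}) is solved by
\begin{equation}\label{lift}
\xi=(D_xQ)^+\bigl(\eta(Q,u,\lambda)-\partial_\lambda Q-D_uQ\cdot\upsilon\bigr),\qquad M^+=M^t(MM^t)^{-1}.
\end{equation}
Joining this to the previous $\xi$, we may assume that (\ref{lift}) holds for $|x|\ge\rho$. Extend the solution to $u\neq0$ by
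\[
\upsilon(su)=s\,\upsilon(u),\qquad\eta(s^2y,su)=s^2\eta(y,u),\qquad\xi(sx,su)=s\,\xi(x,u)\qquad(s>0).
\]
At $u=0$ put $\upsilon=0$ and $\eta=0$, define $\xi$ by (\ref{lift}) for $x\neq0$, and put $\xi(0,0)=0$. Then (\ref{hom}) holds everywhere.

The map $\upsilon$ is smooth off $u=0$ and homogeneous of degree one, so it is locally Lipschitz. The map $\eta$ is supported where $|y|\le c|u|^2$, for some constant $c$. There $\partial_y\eta=O(1)$, $\partial_u\eta=O(|u|)$ and $\partial_\lambda\eta=O(|u|^2)$, so it is locally Lipschitz too. Finally, $\xi$ is smooth for $u\neq0$ and is given by (\ref{lift}) for $|x|>\rho|u|$. So it is locally Lipschitz off $(x,u)=0$, and by homogeneity everywhere.
\end{proof}

\begin{teo}\label{example}
There is a proper smooth mapping $\R^8\to\R^6$ which is Lipschitz stable but not stable.
\end{teo}
\begin{proof}
\emph{Construction.} Add to the component $Q_2$ of $F_{\lambda_0}$ a smooth function of $x$ which vanishes for $|x|\le2$ and equals $|x|^4$ for large $|x|$. The result is proper. Since $dQ_1$ vanishes only at $x=0$, it has rank at least $5$ off the origin.

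Jets of rank $5$ correspond to functions of three variables. Apart from a set of codimension at least $9$, they form finitely many contact orbits, those of the simple singularities with Milnor number at most $6$. Multitransversality to these orbits implies stability of multigerms (\cite{M5}). On the closed unit ball $\mathbb B$, away from the origin, it already holds by Lemma \ref{fields} and b). The multijet transversality theorem therefore gives a proper perturbation $f$, equal to $F_{\lambda_0}$ on $\mathbb B$, such that:
\begin{enumerate}
\item[1)] $f$ has rank at least $5$ off the origin;
\item[2)] the origin is the only critical point over $0$;
\item[3)] the multigerms over all other points are stable.
\end{enumerate}
Let $\chi$ be a smooth function supported in $\mathbb B$ and equal to $1$ near $0$, and put $f_\lambda=f+\chi(F_\lambda-F_{\lambda_0})$. After shrinking $I$, there is a neighbourhood $V$ of $0\in\R^6$ over which all the critical points of the $f_\lambda$ lie in the interior of $\{\chi=1\}$. Shrinking $I$ again, each $f_\lambda$ satisfies 1)--3). This follows from Lemma \ref{fields} over $V$, and from openness and compactness elsewhere.

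The cross-ratio of the pencil at the unique point of rank $4$ is a smooth invariant up to its six values, and it varies with $\lambda$. So $f$ is not stable.

\emph{The unfolding is stable.} Consider the proper mapping $\widetilde f(z,\lambda)=(f_\lambda(z),\lambda)$ from $\R^8\times I$ to $\R^6\times I$. Only its germs at the points $(0,\lambda)$ need checking. Over $\C$ write $q=\sum_{i=1}^4x_i^2v_i$, with pairwise independent $v_i\in\C^2$. Modulo the submodule generated by the derivatives $2x_iv_i$, there remain the constants and the lines $x_i^d\,(\C^2/\C v_i)$, $d\ge1$. Multiples of the components of $q$ remove those with $d\ge3$, and in degree $2$ they leave only the variation of the cross-ratio. So the $\mathcal K_e$-normal space of $q$ is spanned by the constants and the derivatives of $Q^\lambda$ in $u$ and $\lambda$. This is Mather's criterion for stability (\cite{M4}).

All the multigerms of $\widetilde f$ are thus stable. By \cite{M2} and \cite{M5}, every mapping close enough to $\widetilde f$ is equivalent to it by diffeomorphisms as close as we wish to the identity.

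\emph{The unfolding is Lipschitz trivial.} Consider the equation $\partial_\lambda f_\lambda+df_\lambda\cdot\Xi=\Theta\circ\widetilde f$. Over $V\times I$ take $\Theta=(\eta,\upsilon)$ from Lemma \ref{fields}. Take $\Xi=(\xi,\upsilon)$ near the critical points, solve for $\Xi$ by a right inverse of $df_\lambda$ elsewhere, and join these by a partition of unity. Over the remaining points stability provides smooth local solutions, and outside a compact subset of $\R^6$ we take the zero solution. A partition of unity in the target gives, after shrinking $I$, Lipschitz vector fields $\Xi,\Theta$ supported in fixed compact subsets of $\R^8$ and $\R^6$. Their flows from time $\lambda_0$ satisfy
\[
f_\lambda\circ\varphi_\lambda=\psi_\lambda\circ f.
\]
The maps $\widetilde\varphi(z,\lambda)=(\varphi_\lambda(z),\lambda)$ and $\widetilde\psi(y,\lambda)=(\psi_\lambda(y),\lambda)$ are bi-Lipschitz homeomorphisms, where $y$ now denotes a point of $\R^6$.

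\emph{Conclusion.} Let $g$ be close to $f$. Fix a smooth function $\chi_1$ with compact support in $I$ and $\chi_1(\lambda_0)=1$. The mapping $(f_\lambda+\chi_1(\lambda)(g-f),\lambda)$ is close to $\widetilde f$, and so is equivalent to it by diffeomorphisms close to the identity. Restricting to $\lambda=\lambda_0$, we find that $g$ is smoothly equivalent to
\[
\widetilde f:\widetilde f^{-1}(Z)\to Z,
\]
where $Z$ is the graph of a function $\lambda_0+\varepsilon(y)$ with $\varepsilon$ and $d\varepsilon$ uniformly small.

For each $y$, the map $\lambda\mapsto\lambda_0+\varepsilon(\psi_\lambda(y))$ is a contraction, and its fixed point $e(y)$ is Lipschitz in $y$. So $\widetilde\psi$ takes the graph of $e$ onto $Z$, and $\widetilde\varphi$ takes the graph of $e\circ f$ onto $\widetilde f^{-1}(Z)$. The locally bi-Lipschitz homeomorphisms
\[
z\mapsto\widetilde\varphi(z,e(f(z))),\qquad y\mapsto\widetilde\psi(y,e(y))
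\]
carry $f$ to this restriction of $\widetilde f$. Hence $g$ is Lipschitz equivalent to $f$.
\end{proof}

\end{document}
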